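\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\gap}{\vspace{0.1in}}
\newcommand{\onebld}{{\bf 1}}
\newcommand{\wh}{\widehat}
\newcommand{\algrule}{\par\noindent\rule{\textwidth}{0.01in}\par}

\title{Some Polynomially Solvable Matching Markets\\ with Nonlinear Utilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent This paper studies markets with $n$ goods and $m$ types of unit-demand buyers whose
preferences depend on prices in an arbitrary monotone way and are accessible only through comparisons.
The usual price adjustment processes take time proportional to the number $\Lambda$ of price levels.
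We compute their exact outcome, the least market-clearing vector of cutoffs, in
$\mbox{O}(mn^4 \log(m\Lambda) + n^3 \log^2(m\Lambda))$ operations, whatever the supplies and the
masses of the buyers. The method applies the parametric principal pivoting algorithm with a positive
parametric vector to a sequence of small restricted markets. The monotonicity of the parametric path
bounds the number of pivots linearly, and it also forces each restricted solution to locate one
unknown cutoff correctly. As consequences, $\varepsilon$-competitive equilibria and
$\varepsilon$-envy-free rent divisions for general monotone preferences are computable in time
polynomial in the size of the market and $\log(1/\varepsilon)$. The results extend to
piecewise linear utilities with exponentially many pieces, for which the solutions are exact,
and to substitutable demand for bundles.
\end{abstract}

\section{Introduction} \label{sec:intro}

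The computation of market-clearing prices for unit-demand buyers is an old subject. When utility is
quasilinear in money, such prices are the dual solutions of an assignment problem \cite{ShapleyShubik71}.
Taxes, borrowing costs and risk aversion destroy quasilinearity \cite{GKW19}, and the linear program is
lost with it. Much of the theory survives: competitive equilibria exist and there is a least equilibrium
price vector \cite{DemangeGale85}; likewise, a given rent can be divided among the tenants of a house
without envy \cite{ADG91,Su99}. The algorithms are less satisfactory. The adjustment processes of
\cite{CrawfordKnoer81,KelsoCrawford82} raise prices by one increment $\varepsilon$ at a time, so their
running time is exponential in the number of digits of the prices. The methods of \cite{AJM16,DHW13}
accept general utilities but take time exponential in the number of goods, as does nested bisection for
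monotone systems \cite{DQY20}. For piecewise linear utilities, the reference \cite{DHW15} reports a
bound that is polynomial in the number of pieces; it treats general utilities by approximations whose
number of pieces is a power of $1/\varepsilon$. For rent division with piecewise linear utilities, the
reference \cite{ABR22} gives a scheme that is polynomial in $1/\varepsilon$ and places the exact problem in
PPAD\,$\cap$\,PLS. To our knowledge, it has remained open whether either problem can be solved for general
monotone preferences in time polynomial jointly in the size of the market and $\log(1/\varepsilon)$.

\gap

We answer this question affirmatively for both problems (Theorems~\ref{th:equilibrium} and \ref{th:rent}).
Our starting point is the linear-step analysis of the parametric principal pivoting algorithm (PPPA),
which originates in \cite{PangChandrasekaran85} and was extended by Pang and Han \cite{PangHan23} to
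bounded-variable quadratic programs with possibly singular Hessians. The idea there is to choose a parametric
vector to which every nonsingular principal subsystem responds with one sign. The solution path is then
monotone and each variable passes each of its bounds at most once. Market clearing has the
required sign structure, but every price has exponentially many bounds to pass. We therefore run the
PPPA on a restricted market that retains only $\mbox{O}(n)$ breakpoints for each good. The
restricted solution can be far from the true one in all coordinates but one. Our main observation
(Lemma~\ref{lm:localization}) is that, unless it is exactly right, it shares a coarse cell with the true
solution in some coordinate. We are not told which coordinate, but a reweighting of the cells turns this
information into an exact polynomial algorithm (Theorem~\ref{th:main}).

\gap

Several ingredients come from earlier work. The description of a stable outcome by cutoffs is that of
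\cite{AzevedoLeshno16}, and the least-element theory of Z-functions is due to \cite{Tamir74}.
In combinatorial terms, our pivots are the path and cycle augmentations known for stable
allocation with explicit preference lists \cite{BaiouBalinski02,DeanMunshi10}. The characterization of
least prices by overdemanded sets goes back to \cite{DGS86}. The doubling of weights is
Clarkson's device \cite{Clarkson95}. We also note that monotone maps that conserve mass are nonexpansive in the
$\ell_1$-norm \cite{CrandallTartar80}, which links our problem to the fixed-point method of \cite{HLSW25}.
That method uses few queries, but its remaining work is not polynomially bounded and its approximate fixed
point need not be near the least one.

\section{Problem Formulation and the Z-Property} \label{sec:formulation}

There are $n$ goods, indexed by $j \in [n] \triangleq \{1,\cdots,n\}$, with rational supplies $s_j \geq 0$,
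and $m$ types of buyers, indexed by $i \in [m]$, with rational masses $\mu_i > 0$. Individual buyers and indivisible
goods correspond to $\mu_i = s_j = 1$. An {\sl offer} is a pair $(j,k)$ of a good and an integer {\sl price level}
$k \geq 0$. Type $i$ has a strict total order $\succ_i$ on the offers and an outside option. Our only
assumption is that
\begin{equation} \label{eq:monotone}
(j,k) \, \succ_i \, (j,k+1) \qquad \forall \, i, j, k.
\end{equation}
A weak order in which cheaper is never worse is brought to this form by breaking ties in favor of the lower level and then
the lower good index, with the outside option losing all ties. The orders are accessed by pairwise comparisons.
By an {\sl operation} we mean one such comparison, or one comparison or arithmetic operation (including integer
division) on rational numbers. For a vector $a$ and an index set $S$ we write $a(S) \triangleq \sum_{j \in S} a_j$.

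\gap

A {\sl contract} $e = (i,j,k)$ is an offer made to a particular type. Its {\sl rank} is $r_e \triangleq km + i$.
Thus the contracts of good $j$ are numbered $1, 2, \cdots$ in order of price, and any $m$ consecutive ranks
contain exactly one contract of each type. Let $u$ be a vector of positive integer upper bounds and put
$U \triangleq \max\{2, u_1, \cdots, u_n\}$. The {\sl full market} consists of all contracts $e = (i,j,k)$ with
$r_e \leq u_j + m$. A {\sl market} $E$ is any subset of it that contains the contracts with $r_e > u_j$.

\gap

A {\sl cutoff vector} is a real vector $c$ with $0 \leq c \leq u$. It makes the contract $e = (i,j,k)$ available in the amount
\[
b_e(c) \, \triangleq \, \mu_i \, \min\left\{ \, 1, \, \max\{ \, 0, \, r_e - c_j \, \} \, \right\}.
\]
The contract is {\sl open} if $r_e \geq c_j + 1$ and {\sl closed} if $r_e \leq c_j$. We regard the outside option as one
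more contract of each type, which is always open. Each type spends its mass in order of preference:
\begin{equation} \label{eq:allocation}
x_e(c) \, \triangleq \, \min\Big\{ \, b_e(c), \ \max\Big\{ \, 0, \ \mu_i - \sum_{f \, \succ_i \, e} b_f(c) \, \Big\} \Big\},
\end{equation}
where $f$ ranges over the contracts of type $i$ in $E$ and its outside option. We call $e$ {\sl saturated} if $x_e(c) = b_e(c)$.
The demand $z_j(c)$ is the sum of $x_e(c)$ over the contracts of good $j$, and
$z_S(c) \triangleq \sum_{j \in S} z_j(c)$. Market clearing is the complementarity problem with bounded variables:
\begin{equation} \label{eq:CP}
0 \, \leq \, c \, \leq \, u; \qquad
c_j < u_j \ \Rightarrow \ z_j(c) \leq s_j; \qquad
c_j > 0 \ \Rightarrow \ z_j(c) \geq s_j.
\end{equation}
A cutoff vector is {\sl feasible} if it satisfies the first of the two implications. We seek the least solution
of (\ref{eq:CP}) for the full market in time polynomial in $\log U$. The structure that we use is the following.

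\begin{lemma} \label{lm:Z} \rm
In every market $E$, the following two statements hold for cutoff vectors $c$ and $c^{\, \prime}$.

\gap

(a) If $c^{\, \prime}_j \leq c_j$ for $j \in S$ and $c^{\, \prime}_j \geq c_j$ for $j \notin S$, then $z_S(c^{\, \prime}) \geq z_S(c)$.

\gap

(b) If $c^{\, \prime} \geq c$, then every contract saturated at $c$ is saturated at $c^{\, \prime}$.
\end{lemma}

\begin{proof}
Increase a single number $b_e$ in (\ref{eq:allocation}). Then $x_e$ does not decrease, no other $x_f$ increases, and
the total mass of the type, outside option included, remains $\mu_i$. Hence the mass on a family of contracts does not
decrease if the family contains $e$, and does not increase otherwise. The passage from $c$ to $c^{\, \prime}$ in (a)
raises availabilities only at goods in $S$ and lowers them only at the other goods. This proves (a). For (b), raising $c$
does not increase the first term of the minimum in (\ref{eq:allocation}) and does not decrease the second.
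\end{proof}

With $S$ a singleton, part (a) says that $s - z$ is a Z-function. The statement for general $S$ corresponds to nonnegative
column sums in the linear case.

\section{The PPPA for an Explicit Market} \label{sec:PPPA}

In this section the contracts of $E$ are listed, for each good in order of rank. We take the vector $\onebld$ of all ones as the
parametric vector and trace a solution of
\begin{equation} \label{eq:parametric CP}
0 \, \leq \, c \, \leq \, u; \qquad
c_j < u_j \ \Rightarrow \ z_j(c) \leq s_j + \tau; \qquad
c_j > 0 \ \Rightarrow \ z_j(c) \geq s_j + \tau
\end{equation}
as $\tau$ decreases from $\tau_0 \triangleq \sum_i \mu_i$, where $c = 0$ is a solution, to zero.

\subsection{Analysis of the pivot steps}

Let $c$ solve (\ref{eq:parametric CP}) for some $\tau > 0$. Partition the goods into
\[
\alpha \triangleq \{ \, j \mid c_j < u_j, \ z_j(c) = s_j + \tau \, \}, \qquad
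\gamma \triangleq \{ \, j \mid c_j = u_j \, \}, \qquad
\beta \triangleq [n] \setminus (\alpha \cup \gamma).
\]
The goods in $\beta$ have $c_j = 0$ and $z_j(c) < s_j + \tau$.

\gap

A good $j \in \alpha$ has positive demand. Let $e(j)$ be its contract of least rank with $x_{e(j)} > 0$, and let $i(j)$ be the
type of this contract. We first {\sl slide} the cutoff upward:
\begin{equation} \label{eq:slide}
c_j \, \leftarrow \, \min\left\{ \, u_j, \ r_{e(j)} - x_{e(j)}/\mu_{i(j)} \, \right\}.
\end{equation}
This removes only unused availability, so $x$ does not change. If $c_j$ reaches $u_j$, then $j$ moves to $\gamma$. After
the slides, every $j \in \alpha$ has $e(j)$ saturated and $r_{e(j)} - 1 \leq c_j < r_{e(j)} \leq u_j$.

\gap

For $j \in \alpha$, let $f(j)$ be the most preferred unsaturated contract of type $i(j)$. It exists because
this type's outside option is unsaturated. The contracts below $f(j)$ in the order of this type carry no mass,
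so $e(j)$ is preferred to $f(j)$. Moreover, $f(j)$ is open. Indeed, it is not closed; the cutoffs in $\beta \cup \gamma$
are integers; and if $f(j)$ belongs to a good $l \in \alpha$, then it differs from the saturated contract $e(l)$ and so has
larger rank. It remains open while $c_l \leq r_{e(l)}$.

\gap

Define the $n \times |\alpha|$ matrix $P$ by $P_{lj} = 1$ if $f(j)$ is a contract of good $l$, and $P_{lj} = 0$ otherwise.
Given $\delta \in \mathbb{R}^{\alpha}_+$ and $\theta \geq 0$ with $\theta \, \delta_j \leq x_{e(j)}$ for all $j \in \alpha$, set
\begin{equation} \label{eq:move}
c_j \, \leftarrow \, c_j + \theta \, \delta_j / \mu_{i(j)}, \qquad j \in \alpha.
\end{equation}
By Lemma~\ref{lm:Z}(b) and the openness of $f(j)$, the effect is to move the mass $\theta \delta_j$ from $e(j)$ to $f(j)$ for
each $j \in \alpha$. Thus $z$ changes by $\theta \, (P\delta - \delta)$, where $\delta$ is extended by zeros outside $\alpha$.
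Each column of $P$ has at most one nonzero entry, so $P_{\alpha\alpha}$ describes a digraph on $\alpha$ with out-degrees at most one.
There are two cases.

\gap

{\bf (1)} The digraph has no cycle (a loop counts as a cycle). Then $P_{\alpha\alpha}$ is nilpotent and
\[
\delta \, \triangleq \, ( \, \mathbb{I} - P_{\alpha\alpha} \, )^{-1} \onebld \, = \, \onebld + P_{\alpha\alpha}\onebld + P_{\alpha\alpha}^2\onebld + \cdots
\]
has integer components between $1$ and $n$. This is the sign condition that defines an $n$-step vector in \cite{PangHan23}.
We apply (\ref{eq:move}) and decrease $\tau$ by $\theta$, where
\begin{equation} \label{eq:ratio 1}
\theta \, \triangleq \, \min\left\{ \, \tau, \ \min_{j \in \alpha} \, \frac{x_{e(j)}}{\delta_j}, \
\min_{j \in \beta} \, \frac{s_j + \tau - z_j(c)}{1 + (P\delta)_j} \, \right\}.
\end{equation}
The equations for $\alpha$ persist, the ratio test protects $\beta$, and the demands in $\gamma$ do not decrease.
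Hence (\ref{eq:parametric CP}) holds throughout the step.

\gap

{\bf (2)} The digraph has a cycle $C$, so that $\mathbb{I} - P_{\alpha\alpha}$ is singular. We take for $\delta$ the indicator vector
of $C$, keep $\tau$ fixed, and apply (\ref{eq:move}) with
\begin{equation} \label{eq:ratio 2}
\theta \, \triangleq \, \min_{j \in C} \, x_{e(j)}.
\end{equation}
Since $P\delta = \delta$, the demands do not change and (\ref{eq:parametric CP}) again holds throughout.

\gap

\algrule
\noindent {\bf Algorithm I: The PPPA for (\ref{eq:CP}) with $E$ listed}
\algrule

\gap

\noindent {\bf Initialization.} Let $c = 0$ and $\tau = \tau_0$. Sort the contracts of each type by preference.

\gap

\noindent {\bf General iteration.} Perform the slides (\ref{eq:slide}). Form $P$ and take the step (\ref{eq:move}), with
$\theta$ given by (\ref{eq:ratio 1}) in case (1) and by (\ref{eq:ratio 2}) in case (2). Update $\tau$, $x$ and the index sets.
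Stop if $\tau = 0$; otherwise repeat. \hfill $\Box$

\algrule

\subsection{Termination and strict overdemand}

Part (c) of the next result is where the positivity of the parametric vector pays off a second time. No nondegeneracy is assumed.

\begin{proposition} \label{pr:PPPA} \rm
For every market $E$, the following three statements hold.

\gap

(a) Algorithm~I stops after at most $|E| + n + 1$ iterations and $\mbox{O}(n|E|)$ operations.

\gap

(b) Its output $c^E$ solves (\ref{eq:CP}), and $c^E \leq c^{\, \prime}$ for every feasible $c^{\, \prime}$.

\gap

(c) If $S \neq \emptyset$ and $y$ is a cutoff vector with $y_j < c^E_j$ for $j \in S$ and $y_j \geq c^E_j$ for $j \notin S$,
then $z_S(y) > s(S)$.
\end{proposition}

\begin{proof}
The algorithm traces a continuous path along which $c$ is nondecreasing and (\ref{eq:parametric CP}) holds. An iteration ends
with $\tau = 0$, or with some $e(j)$ closed, or with a good leaving $\beta$. A closed contract is never reopened and no good returns to $\beta$.
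This gives the number of iterations.

By (\ref{eq:monotone}), sorting the contracts of a type means merging $n$ sorted lists, which costs $\mbox{O}(|E| \log 2n)$ in all.
The contract $e(j)$ is found by a pointer that moves upward in rank, because the contracts it passes become closed or $j$ enters $\gamma$.
The contract $f(j)$ is found by a pointer that moves down the list of its type, by Lemma~\ref{lm:Z}(b). These pointers move
$\mbox{O}(|E|)$ times in total. The rest of an iteration works on a digraph with at most $n$ arcs and costs $\mbox{O}(n)$. This proves (a).

\gap

The output solves (\ref{eq:CP}) because $\tau = 0$ at termination. Note that $\tau > 0$ at all earlier points of the path.
Let $c^{\, \prime}$ be feasible and suppose that $c^E \leq c^{\, \prime}$ fails. Consider the last point $(c,\tau)$ of the path with
$c \leq c^{\, \prime}$. There $\tau > 0$, and some good $j$ with $c_j = c^{\, \prime}_j$ is about to be raised. Only goods in $\alpha$
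are raised, so $c^{\, \prime}_j < u_j$ and $z_j(c) = s_j + \tau$. Lemma~\ref{lm:Z}(a) gives $z_j(c^{\, \prime}) \geq z_j(c) > s_j$,
contradicting feasibility. This proves (b).

\gap

For (c), choose a point $(c,\tau)$ of the path with $\tau > 0$ so near the end that $c_j > y_j \geq 0$ for all $j \in S$.
By (\ref{eq:parametric CP}), $z_S(c) \geq s(S) + \tau |S|$. Since $c_j \leq c^E_j \leq y_j$ for $j \notin S$,
Lemma~\ref{lm:Z}(a) yields $z_S(y) \geq z_S(c) > s(S)$.
\end{proof}

\noindent {\bf A computational remark.} Each iteration changes $x$ and $\tau$ by integer multiples of $\theta$, and each ratio test
divides by an integer not exceeding $n+1$. So the common denominator of $x$ and $\tau$ grows by a factor of at most $n+1$ per
iteration. A cutoff that is not an integer equals $r_{e(j)} - x_{e(j)}/\mu_{i(j)}$. Hence all numbers have encoding length polynomial
in $|E|$, $\log U$, and the encoding length of $(\mu,s)$. \hfill $\Box$

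\section{Grids and Restricted Markets} \label{sec:grids}

From now on, $z$ denotes the demand of the full market and $c^{\, *}$ its least solution. Proposition~\ref{pr:PPPA} applies to this market,
although it is too large for Algorithm~I to be run on it.

\gap

A {\sl grid} $G$ assigns to each good $j$ a set $G_j$ of integers in $[0,u_j]$ that contains $0$ and $u_j$. Consecutive points $a < b$ of $G_j$
bound a half-open {\sl cell} $(a,b]$, which is {\sl short} if $b = a + 1$ and {\sl long} otherwise. The {\sl restricted market} is
\[
E(G) \, \triangleq \, \left\{ \, e = (i,j,k) \, \mid \, g < r_e \leq g + m \mbox{ for some } g \in G_j \, \right\}.
\]
In words, for each grid point and each type we keep the cheapest contract above that point. Let $\wh{z}$ and $\wh{c}$ be the demand and the
least solution of $E(G)$. We call a cutoff vector {\sl resolved} if each of its components is a grid point or lies in a short cell.

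\begin{lemma} \label{lm:agreement} \rm
At a resolved cutoff vector $c$, the full and restricted markets have the same allocation. In particular, $\wh{z}(c) = z(c)$.
\end{lemma}

\begin{proof}
Both $g \triangleq \lfloor c_j \rfloor$ and $g^{\, \prime} \triangleq \lceil c_j \rceil$ belong to $G_j$. The contracts of good $j$ with
rank at most $g$ are closed. Those with rank in $(g, g^{\, \prime} + m]$ belong to both markets. Any contract of larger rank is less
preferred than the open contract of the same type with rank in $(g^{\, \prime}, g^{\, \prime} + m]$; in either market it carries no mass and has no
effect on (\ref{eq:allocation}).
\end{proof}

The following lemma is the key to the paper.

\begin{lemma} \label{lm:localization} \rm
For every grid, either $\wh{c} = c^{\, *}$, or there is a good $j$ such that $\wh{c}_j$ and $c^{\, *}_j$ lie in the same long cell.
\end{lemma}

\begin{proof}
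Suppose there is no such good. We construct a resolved vector $y$ between the two solutions. If $\wh{c}_j = c^{\, *}_j$, let $y_j$ be
this common value; it is zero or lies in a short cell. Otherwise, let $(a,b]$ be the cell that contains the larger of the two numbers and put
\[
y_j \, \triangleq \, \max\left\{ \, a, \ \min\{ \, \wh{c}_j, \, c^{\, *}_j \, \} \, \right\},
\qquad \mbox{so that} \qquad
\min\{ \, \wh{c}_j, \, c^{\, *}_j \, \} \, \leq \, y_j \, < \, \max\{ \, \wh{c}_j, \, c^{\, *}_j \, \}.
\]
If $(a,b]$ is long, then by our supposition the smaller number is at most $a$, and $y_j = a$. If it is short, then $y_j \in [a,a+1)$.
Hence $y$ is resolved, and $\wh{z}(y) = z(y)$ by Lemma~\ref{lm:agreement}.

\gap

Let $S \triangleq \{ j \mid \wh{c}_j > c^{\, *}_j \}$ and assume that $S$ is nonempty. We have
\[
c^{\, *}_j \, \leq \, y_j \, < \, \wh{c}_j \quad (j \in S), \qquad \wh{c}_j \, \leq \, y_j \, \leq \, c^{\, *}_j \quad (j \notin S).
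\]
Therefore
\[
s(S) \, < \, \wh{z}_S(y) \, = \, z_S(y) \, \leq \, z_S(c^{\, *}) \, \leq \, s(S).
\]
The first inequality is Proposition~\ref{pr:PPPA}(c) for the restricted market. The second is Lemma~\ref{lm:Z}(a). The third
holds because $c^{\, *}$ is feasible and $c^{\, *}_j < \wh{c}_j \leq u_j$ on $S$. This contradiction shows that $\wh{c} \leq c^{\, *}$.
Exchanging the roles of the two markets gives $c^{\, *} \leq \wh{c}$.
\end{proof}

\section{The Case of Exponentially Many Price Levels} \label{sec:main}

Lemma~\ref{lm:localization} supplies at most $n$ long cells, of which one contains the corresponding component of $c^{\, *}$. We keep a
weight $\omega_j(r) > 0$ on each rank $r \in [u_j]$, with total $W_j$, and choose grids whose long cells are light. Then the weights
of all these cells can be doubled at little cost to the totals. Specifically, for $l \in [2n]$ let $\rho_{jl}$ be the least
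integer $r$ with $\omega_j(1) + \cdots + \omega_j(r) \geq l \, W_j/(2n)$, and put
\begin{equation} \label{eq:grid}
G_j \, \triangleq \, \{ 0 \} \, \cup \, \left\{ \, \rho_{jl} - 1, \ \rho_{jl} \, \mid \, l \in [2n] \, \right\}.
\end{equation}
This set contains $\rho_{j,2n} = u_j$ and has at most $4n+1$ points. With $\rho_{j0} \triangleq 0$, every long cell has the form
$(\rho_{j,l-1}, \, \rho_{jl} - 1]$. By the definition of $\rho_{j,l-1}$ and $\rho_{jl}$, its ranks have total weight less than $W_j/(2n)$.

\gap

\algrule
\noindent {\bf Algorithm II: The least solution of (\ref{eq:CP}) for the full market}
\algrule

\gap

\noindent {\bf Initialization.} Let $\omega_j(r) = 1$ for all $j \in [n]$ and $r \in [u_j]$.

\gap

\noindent {\bf Main computations.} Form the grid (\ref{eq:grid}) and compute $\wh{c}$ by applying Algorithm~I to $E(G)$.
If no component of $\wh{c}$ lies in a long cell, return $\wh{c}$ with its allocation and stop.

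\gap

\noindent {\bf Updates of the weights.} For every $j$ such that $\wh{c}_j$ lies in a long cell $(a,b]$, double $\omega_j(r)$ for
$a < r \leq b$. Return to the main computations. \hfill $\Box$

\algrule

\begin{theorem} \label{th:main} \rm
Algorithm~II returns $c^{\, *}$ and the allocation $x(c^{\, *})$ after at most $6n \ln U + 1$ calls of Algorithm~I. It uses
$\mbox{O}(mn^4 \log U + n^3 \log^2 U)$ operations, on numbers whose encoding length is polynomial in $m$, $n$, $\log U$, and the encoding
length of $(\mu,s)$.
\end{theorem}

\begin{proof}
If the algorithm stops, then $\wh{c} = c^{\, *}$ by Lemma~\ref{lm:localization}. This vector is resolved, so the allocation is correct by
Lemma~\ref{lm:agreement}. To count the calls, consider
\[
\Phi \, \triangleq \, \prod_{j \, : \, c^{\, *}_j > 0} \frac{\omega_j( \lceil c^{\, *}_j \rceil )}{W_j}.
\]
Initially $\Phi \geq U^{-n}$, and always $\Phi \leq 1$. In a round that does not stop, some $\wh{c}_j$ shares a long cell with $c^{\, *}_j$.
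This is clear if $\wh{c} = c^{\, *}$, and otherwise it is Lemma~\ref{lm:localization}. So at least one numerator doubles and none decreases,
while each denominator grows by a factor of at most $1 + 1/(2n)$. Hence $\Phi$ is multiplied by at least
$2 \, (1 + 1/(2n))^{-n} \geq 2/\sqrt{e}$. As $\ln 2 - \frac{1}{2} > \frac{1}{6}$, there are at most $6n \ln U$ such rounds.

\gap

Each restricted market has at most $mn(4n+1)$ contracts, so each call costs $\mbox{O}(mn^3)$ by Proposition~\ref{pr:PPPA}(a).
After $t$ rounds, $\omega_j$ is constant on each of at most $2t+1$ intervals of ranks, and its values are integers not exceeding $2^t$.
Storing it in this form, we obtain $G_j$ and update $\omega_j$ by one scan of $\mbox{O}(t + n)$ operations. Summing over the goods and the
rounds gives the operation count. The claim on encoding lengths follows from the computational remark in Section~\ref{sec:PPPA}.
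\end{proof}

\section{Competitive Equilibria and Rent Division} \label{sec:applications}

We now pass from cutoffs to prices. Let $u = m\kappa$ for an integer vector $\kappa \geq \onebld$, and define the {\sl posted levels}
\begin{equation} \label{eq:levels}
k_j \, \triangleq \, \max\left\{ \, \lceil c^{\, *}_j/m \rceil - 1, \ 0 \, \right\},
\qquad \mbox{so that} \qquad
mk_j \, \leq \, c^{\, *}_j \, \leq \, m(k_j + 1) \, \leq \, u_j.
\end{equation}
The first inequality is strict when $c^{\, *}_j > 0$. Write the outside option as a good $0$ whose price is irrelevant. Let $\Gamma$ be the
set of pairs $(i,j)$ with $j \in \{0\} \cup [n]$ such that
\[
(j,k_j) \, \succeq_i \, (l, k_l + 1) \qquad \forall \, l \in \{0\} \cup [n].
\]

\begin{lemma} \label{lm:Gamma} \rm
The following two statements hold.

\gap

(a) If $x(c^{\, *})$ gives type $i$ a positive amount of $j$, then $(i,j) \in \Gamma$.

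\gap

(b) If $S$ is a nonempty set of goods with $c^{\, *}_j > 0$, then the types joined to $S$ by $\Gamma$ have total mass greater than $s(S)$.
\end{lemma}

\begin{proof}
By (\ref{eq:levels}), the contracts of good $j$ below level $k_j$ are closed and those at level $k_j + 1$ are open. A contract that carries mass
is at least as good as every open contract of its type. Together with (\ref{eq:monotone}), this gives (a).
For (b), put $y_j = mk_j$ for $j \in S$ and $y_j = m(k_j+1)$ for $j \notin S$. At $y$, every type puts its whole mass on its best open contract,
and a type whose choice is in $S$ is joined to $S$ by $\Gamma$. Proposition~\ref{pr:PPPA}(c) gives $z_S(y) > s(S)$.
\end{proof}

\subsection{Competitive equilibria}

Let each type have a complete and transitive preference $\succeq_i$ on the pairs (good, price) and the outside option. Assume that a lower price
for the same good is weakly preferred, and that the outside option is strictly preferred to every good at a known price $\bar{p} > 0$.
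Continuity is not required. An {\sl $\varepsilon$-equilibrium} consists of prices $p \geq 0$ and an allocation of each type's mass to the
goods and the outside option such that:

\gap

(i) no good is oversold, and every good with a positive price is sold out;

\gap

(ii) if type $i$ receives a positive amount of $j$, then $(j,p_j) \succeq_i (l, p_l + \varepsilon)$ for all $l \in \{0\} \cup [n]$.

\gap

\noindent For $\varepsilon = 0$ this is a competitive equilibrium.

\begin{theorem} \label{th:equilibrium} \rm
Let $\varepsilon > 0$ and $\Lambda \triangleq \max\{ 2, \lceil \bar{p}/\varepsilon \rceil \}$. An $\varepsilon$-equilibrium can be computed in
$\mbox{O}(mn^4 \log(m\Lambda) + n^3 \log^2(m\Lambda))$ operations.
\end{theorem}

\begin{proof}
Let level $k$ stand for the price $\varepsilon k$, apply Theorem~\ref{th:main} with $u = m\Lambda \onebld$, and put $p_j = \varepsilon k_j$.
A good with $c^{\, *}_j = u_j$ is available only at level $\Lambda$ and has no demand. So (\ref{eq:CP}) gives $z(c^{\, *}) \leq s$, with equality
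in every component where $c^{\, *}_j > 0$. This implies (i), and (ii) is Lemma~\ref{lm:Gamma}(a).
\end{proof}

\begin{remark}
A factor $\log \Lambda$ is unavoidable. Let $s = \onebld$, and let each good $j$ be acceptable only to two types of unit mass, who want no other
good and accept it exactly up to a level $t_j < \Lambda$. Conditions (i) and (ii) force $k_j = t_j$ when $p = \varepsilon k$, so
$n \log_2 \Lambda$ comparisons are needed in the worst case. \hfill $\Box$
\end{remark}

\subsection{Rent division}

There are $n$ tenants, $n$ rooms, and a total rent $R$. Preferences are monotone as above, but there is no outside option and prices range over
$\mathbb{R}$. We assume that a number $\Delta > 0$ is known such that, for every tenant and all rooms $j$ and $l$,
\begin{equation} \label{eq:Delta}
(j, \, R/n - \Delta) \, \succ_i \, (l, \, R/n) \qquad \mbox{and} \qquad (j, \, R/n) \, \succ_i \, (l, \, R/n + \Delta).
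\end{equation}
A division is {\sl $\varepsilon$-envy-free} if its prices sum to exactly $R$ and each tenant $i$ receives a distinct room $j$ with
$(j, p_j - \varepsilon) \succeq_i (l,p_l)$ for all $l$. We shall meet the total rent by varying the upper bounds, so we write $c^{\, *}(u)$
to display them. The demand of the full market at a given $c$ is the same for all $u \geq c$.

\begin{lemma} \label{lm:bounds} \rm
Let $u^{\, \prime} \leq u$. Then $c^{\, *}(u^{\, \prime}) \leq c^{\, *}(u)$. Equality holds under either of the following conditions:

\gap

(a) $c^{\, *}(u) \leq u^{\, \prime}$;

\gap

(b) $c^{\, *}_j(u^{\, \prime}) < u^{\, \prime}_j$ for every $j$ with $u^{\, \prime}_j < u_j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:Z}(a), the componentwise minimum of $c^{\, *}(u)$ and $u^{\, \prime}$ is feasible for the bounds $u^{\, \prime}$.
Proposition~\ref{pr:PPPA}(b) gives the inequality. For equality it suffices that $c^{\, *}(u^{\, \prime})$ be feasible for $u$. This can fail only
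at a good with $c^{\, *}_j(u^{\, \prime}) = u^{\, \prime}_j < u_j$. Under (b) there is no such good. Under (a), such a good has
$c^{\, *}_j(u) = c^{\, *}_j(u^{\, \prime}) < u_j$, and hence $z_j(c^{\, *}(u^{\, \prime})) \leq z_j(c^{\, *}(u)) \leq s_j$.
\end{proof}

\begin{theorem} \label{th:rent} \rm
Let $\varepsilon > 0$ and $D \triangleq \lceil 2\Delta/\varepsilon \rceil$. Under (\ref{eq:Delta}), an $\varepsilon$-envy-free division can be
computed with $\mbox{O}(n \log 2D)$ calls of Algorithm~II, each with $U \leq 2nD$, and one bipartite matching. The time is thus polynomial in $n$ and
$\log D$.
\end{theorem}

\begin{proof}
Take $m = n$ and $\mu = \onebld$, rank the outside option last, and let level $k$ stand for the price $R/n + (k - D)\varepsilon/2$. Give room $n$
supply $0$ and every other room supply $1$. For an integer vector $\kappa \geq \onebld$, define
$K(\kappa) \triangleq \lceil c^{\, *}(m\kappa)/m \rceil$ componentwise. By Lemma~\ref{lm:bounds}, $K$ is monotone, $K(\kappa) \leq \kappa$, and
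$K(K(\kappa)) = K(\kappa)$ whenever $K(\kappa) \geq \onebld$.

\gap

Total demand is $n$ and total supply is $n-1$. So for the bounds $u = mt\onebld$, some room has its cutoff at the upper bound and has positive demand,
necessarily at level $t$. Level $K_l(t\onebld)$ of any room $l$ is open, so by (\ref{eq:Delta}) it must exceed $t - D$ when $t \in \{D, 2D\}$.
Hence $\kappa \triangleq K(D\onebld)$ and $\kappa^{\, \prime} \triangleq K(2D\onebld)$ satisfy
\begin{equation} \label{eq:invariant}
\onebld \, \leq \, \kappa \, \leq \, \kappa^{\, \prime}, \qquad K(\kappa) = \kappa, \qquad K(\kappa^{\, \prime}) = \kappa^{\, \prime}, \qquad
\onebld^{\top} \kappa \, \leq \, nD \, \leq \, \onebld^{\top} \kappa^{\, \prime}.
\end{equation}
Suppose that $\kappa^{\, \prime}_j - \kappa_j \geq 2$ for some $j$. Let $\kappa^{\, \prime\prime}$ be $\kappa^{\, \prime}$ with its $j$th component
replaced by $\lfloor (\kappa_j + \kappa^{\, \prime}_j)/2 \rfloor$, and compute $\lambda \triangleq K(\kappa^{\, \prime\prime})$. Then
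$\kappa \leq \lambda \leq \kappa^{\, \prime\prime}$ and $K(\lambda) = \lambda$. Moreover, $\lambda_j = \kappa^{\, \prime\prime}_j$. Otherwise
Lemma~\ref{lm:bounds}(b) would give $\lambda = K(\kappa^{\, \prime}) = \kappa^{\, \prime}$, which is impossible because $\lambda_j < \kappa^{\, \prime}_j$.
Replace $\kappa$ by $\lambda$ if $\onebld^{\top} \lambda \leq nD$, and replace $\kappa^{\, \prime}$ by $\lambda$ otherwise. This preserves
(\ref{eq:invariant}), halves the $j$th gap (rounding up), and increases no gap. After $\mbox{O}(n \log 2D)$ steps we have
$\kappa^{\, \prime} \leq \kappa + \onebld$. We can then choose an integer vector $\nu$ with $\kappa \leq \nu \leq \kappa + \onebld$ and
$\onebld^{\top} \nu = nD$. The prices $p_j \triangleq R/n + (\nu_j - D)\varepsilon/2$ sum to $R$.

\gap

For the bounds $u = m\kappa$, all cutoffs are positive and the posted levels are $\kappa - \onebld$. By Lemma~\ref{lm:Gamma}(b), every nonempty set
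$S$ of rooms is joined by $\Gamma$ to more than $s(S) \geq |S| - 1$ tenants. By Hall's theorem, $\Gamma$ contains a perfect matching.
If tenant $i$ is matched to room $j$, then $(j, \kappa_j - 1) \succeq_i (l, \kappa_l)$ for all $l$. The price of level $\kappa_j - 1$ is at least
$p_j - \varepsilon$, and that of level $\kappa_l$ is at most $p_l$. Hence the division is $\varepsilon$-envy-free.
\end{proof}

\subsection{Piecewise linear utilities}

Let the preferences be given by continuous, strictly decreasing, piecewise linear utilities $v_{ij}(p_j)$, with $v_{i0} = 0$ for the outside
option if there is one. Assume that all breakpoints, slopes and intercepts, as well as $R$, are ratios of integers of absolute value at most $2^L$.
The pieces need not be listed. We ask only for a routine that returns, in polynomial time, a piece of $v_{ij}$ containing a given rational price.
There may thus be exponentially many pieces. For listed pieces and individual buyers, part (a) below overlaps with \cite{DHW15}.

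\begin{theorem} \label{th:exact} \rm
For such utilities, each of the following can be computed exactly in time polynomial in $m$, $n$, $L$, and the encoding length of $(\mu,s)$:

\gap

(a) a competitive equilibrium whose price vector is the least among all equilibria;

\gap

(b) an envy-free division of the rent $R$.
\end{theorem}

\begin{proof}
All slopes have magnitude between $2^{-L}$ and $2^L$, so $\bar{p}$ and $\Delta$ can be taken of size $2^{\mbox{\scriptsize O}(L)}$.
For (a), apply Theorem~\ref{th:equilibrium} with an $\varepsilon$ to be chosen. Let $J_j \subseteq [0,\infty)$ be the intersection over all $i$ of
the returned pieces of $v_{ij}$ that contain $\varepsilon k_j$. Consider the linear program
\[
\begin{array}{ll}
\displaystyle{\operatornamewithlimits{\mbox{\bf minimize}}_{p, \ \eta \, \geq \, 0}} & \eta \\ [0.1in]
\mbox{\bf subject to} & p_j \in J_j \ \mbox{ for all $j$}; \qquad p_j = 0 \ \mbox{ if $c^{\, *}_j = 0$}; \\ [5pt]
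& v_{ij}(p_j) \, \geq \, v_{il}(p_l) - \eta \qquad \forall \, (i,j) \in \Gamma, \ \forall \, l \in \{0\} \cup [n].
\end{array}
\]
The point $(p,\eta) = (\varepsilon k, 2^L \varepsilon)$ is feasible. The program has $n+1$ variables and coefficients of encoding length
$\mbox{O}(L)$. Its optimal value is therefore either zero or at least $2^{-\varphi}$, where $\varphi$ is a polynomial in $n$ and $L$ that does not
depend on $\varepsilon$, $\Gamma$ or the intervals; see \cite[Chapter~10]{Schrijver86}. Take $\varepsilon = 2^{-\varphi - L - 1}$. Then the optimal
value is zero, and an optimal $p$ is found in polynomial time. By Lemma~\ref{lm:Gamma}(a), $p$ and the allocation $x(c^{\, *})$ form a competitive equilibrium.

Let $p^{\, \prime}$ be another equilibrium price vector and suppose that $S \triangleq \{ j \mid p^{\, \prime}_j < p_j \}$ is nonempty. Then $c^{\, *}_j > 0$
on $S$. A type joined to $S$ by $\Gamma$ has an optimal good in $S$ at the prices $p$. At $p^{\, \prime}$ it strictly prefers that good to
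every option outside $S$. By Lemma~\ref{lm:Gamma}(b), the goods in $S$ are oversold at $p^{\, \prime}$, a contradiction.

\gap

For (b), start from the division of Theorem~\ref{th:rent} and choose the intervals around its prices. In the linear program, replace $\Gamma$ by the
matching, omit the outside option, and replace the conditions $p_j = 0$ by $\onebld^{\top} p = R$. The division is feasible with $\eta = 2^L \varepsilon$, and
the same choice of $\varepsilon$, with $\varphi$ taken for this program, makes the optimal value zero.
\end{proof}

\section{Some Extended Problem Classes} \label{sec:extended}

Sections~\ref{sec:grids} and \ref{sec:main} use unit demand only through Lemma~\ref{lm:Z}(a), Proposition~\ref{pr:PPPA} and Lemma~\ref{lm:agreement}.
We verify their counterparts for buyers who demand bundles, as in \cite{KelsoCrawford82}. Let the supplies be integers. Facing a vector
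$k$ of price levels, buyer $i \in [m]$ demands a set $D_i(k) \subseteq [n]$, which is returned by a {\sl demand query}. We assume
substitutability and the law of aggregate demand \cite{HatfieldMilgrom05}: for $k \leq k^{\, \prime}$,
\begin{equation} \label{eq:substitutes}
\left[ \, j \in D_i(k) \mbox{ and } k^{\, \prime}_j = k_j \, \right] \ \Rightarrow \ j \in D_i(k^{\, \prime}); \qquad \qquad
| \, D_i(k^{\, \prime}) \, | \, \leq \, | \, D_i(k) \, |.
\end{equation}
Cutoffs are now integers. In a market $E$, buyer $i$ faces at good $j$ the level of its cheapest contract in $E$ with rank above $c_j$,
and $z_j(c)$ is the number of buyers who demand $j$.

\begin{theorem} \label{th:bundles} \rm
Under (\ref{eq:substitutes}), the least integer solution of (\ref{eq:CP}) for the full market can be computed with $\mbox{O}(mn^3 \log U)$ demand
queries, and in time polynomial in $m$, $n$ and $\log U$.
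\end{theorem}

\begin{proof}
Raise the level of one good $j$ for one buyer. The buyer keeps all other goods and its bundle does not grow. So the number of goods that it demands
in $S$ does not decrease if $j \notin S$ and does not increase if $j \in S$. This gives Lemma~\ref{lm:Z}(a).
Lemma~\ref{lm:agreement} holds because, at grid points, all buyers face the same levels in the two markets.

\gap

Replace Algorithm~I by its discrete form: starting from $c = 0$, raise $c_j$ by one as long as some $j$ has $c_j < u_j$ and $z_j(c) > s_j$.
Steps that close no contract of $E$ change no level and can be taken at once, so $m + |E|$ demand queries suffice. As in
Proposition~\ref{pr:PPPA}(b), the path cannot pass any feasible vector, so its end point $c^E$ is the least one. A step at $j$ affects at most one buyer,
so it lowers $z_j$ by at most one, and it lowers no other demand. Hence $z_j \geq s_j$ from the first step at $j$ onward, and $c^E$ solves (\ref{eq:CP}).

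To verify Proposition~\ref{pr:PPPA}(c) for an integer $y$, let $c$ be the vector just before the last step at a good in $S$. Then
$c_j \geq c^E_j - 1 \geq y_j$ for $j \in S$ and $c_j \leq y_j$ for $j \notin S$. Every good in $S$ has been raised or is about to be raised,
so $z_j(c) \geq s_j$ on $S$, with strict inequality for the good about to be raised. Thus $z_S(y) \geq z_S(c) > s(S)$.

\gap

The vector $y$ in the proof of Lemma~\ref{lm:localization} is integral when $\wh{c}$ and $c^{\, *}$ are. That proof, and the count of rounds in
Theorem~\ref{th:main}, therefore apply unchanged.
\end{proof}

If no buyer demands a good at level $\Lambda$ and $u = m\Lambda\onebld$, the result has the same meaning as before. Every buyer receives the bundle that it
demands at levels between $k_j$ and $k_j + 1$, no good is oversold, and every good with $k_j > 0$ is sold out.

\section{Conclusions}

We have shown that matching markets and rent division with arbitrary monotone preferences can be solved in time polynomial in the number of
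digits of the prices. The monotone path of the PPPA serves twice: it solves each restricted market in a linear number of pivots, and it yields the strict
inequality by which a restricted solution locates one true cutoff. The logarithmic dependence on the number of price levels cannot be removed in the
comparison model, but a gap remains between our upper bound and the lower bound of $n \log_2 \Lambda$ comparisons.

\end{document}
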